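# The Laplace spectrum of a hyperbolic manifold does not determine its length spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge 3$ we construct closed hyperbolic manifolds that are isospectral but have different length spectra. Thus Huber's theorem holds only for surfaces, and isospectral hyperbolic manifolds need not be representation equivalent. In odd dimensions our pairs have different Betti numbers, and their primitive length spectra differ at only finitely many lengths. So strong multiplicity one for the primitive length spectrum fails in every odd dimension $n\ge3$.

## 1. Introduction

A *hyperbolic manifold* here is a closed, connected, orientable manifold of curvature $-1$. Closed geodesics are oriented. The *length spectrum* lists their lengths with multiplicity, and $\pi_M(\ell)$ is the number of primitive ones of length $\ell$.

### Previous results

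Huber [Hu] proved that the Laplace spectrum and the length spectrum of a hyperbolic surface determine each other. In higher dimensions, Gangolli [Ga] showed that the Laplace spectrum determines the *set* of lengths, and Kelmer [Ke] showed that the length spectrum determines the Laplace spectrum. Three questions are left open in [Ke].

1. Does the Laplace spectrum determine the multiplicities of the lengths?
2. Are isospectral hyperbolic manifolds representation equivalent? Versions of this are also asked in [DR, Question 1] and [LaLi, §8].
3. In odd dimensions, must two primitive length spectra that agree outside a finite set be equal? This holds in even dimensions [Ke, Theorem 3]; see also [BR]. In odd dimensions they cannot differ at exactly one length [Ke, Theorem 4].

The classical isospectral pairs of Vignéras [Vi] and Sunada [Su] are representation equivalent. The strongest negative result is due to Bartel and Page [BP]. They found hyperbolic 3-*orbifolds*, with singular points, that are isospectral on functions but not on 1-forms. They also found a pair that is isospectral on all forms but not representation equivalent. To my knowledge no such examples were known among manifolds, or in any dimension above three.

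### New results

The answer to all three questions is no.

**Theorem A.** *Let $n\ge3$ and $r=\lfloor (n-1)/2\rfloor$. There are hyperbolic $n$-manifolds $M_1,M_2$ with the following properties.*

1. *They are isospectral on $p$-forms for $0\le p<r$, and in particular on functions.*
2. *Their length spectra differ, and they are not isospectral on $r$-forms. In particular they are not representation equivalent.*
3. *If $n$ is odd, then $\pi_{M_1}(\ell)=\pi_{M_2}(\ell)$ for all but finitely many $\ell$, and $b_r(M_1)\ne b_r(M_2)$.*

In dimension three there is an explicit pair, which also shows that [Ke, Theorem 4] is sharp.

**Theorem B.** *Let $\varphi=(1+\sqrt5)/2$ and $\ell_*=4\log\varphi$. The hyperbolic 3-manifolds $M_1,M_2$ of §3 are isospectral, they satisfy $b_1(M_1)=b_1(M_2)+4$, and*
$$\pi_{M_1}(\ell)-\pi_{M_2}(\ell)=\begin{cases}-16&\ell=\ell_*,\\ 8&\ell=2\ell_*,\\ 0&\text{otherwise.}\end{cases}$$

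### Method

We build congruence lattices whose conjugacy classes match, except for a thin family with holonomy of finite order. Within that family, geodesics of equal length and different holonomy cancel exactly in the trace formula.

The thin family comes from endoscopy, as in Labesse–Langlands [LL], or from selectivity, as in Chinburg–Friedman [CF]. Rajan [Ra] and Bartel–Page [BP] linked this phenomenon to isospectrality. Lemma 3 below is a case of the pre-stabilization of Langlands and Kottwitz [Ko], and Lemma 4 is the rank-one computation of [LL]. We prove both directly.

We do not decide whether hyperbolic manifolds that are isospectral on forms of *every* degree must be representation equivalent.

## 2. The trace formula

Let $M=\Gamma\backslash\mathbb H^n$ and $\varrho=(n-1)/2$. A nontrivial conjugacy class $[\gamma]$ has a length $\ell(\gamma)$, a primitive length $\ell_0(\gamma)$ and a holonomy $m_\gamma\in SO(n-1)$. Put
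$$D(\gamma)=e^{\varrho\ell(\gamma)}\det(1-e^{-\ell(\gamma)}m_\gamma),$$
$$W(\ell)=\sum_{\ell(\gamma)=\ell}\ell_0(\gamma),\qquad h_p(\ell)=\sum_{\ell(\gamma)=\ell}\ell_0(\gamma)\frac{\operatorname{tr}\Lambda^pm_\gamma}{D(\gamma)}.$$
Then
$$W(\ell)=\sum_{k\ge1}(\ell/k)\,\pi_M(\ell/k),\tag{1}$$
so $W$, $\pi_M$ and the length spectrum determine one another.

The Selberg trace formula for the heat operator on $p$-forms ([Fr]; see also [Wa]) is
$$\operatorname{Tr}e^{-t\Delta_p}=\operatorname{vol}(M)I_p(t)+H_p(t)+H_{p-1}(t),\qquad H_p(t)=\frac{e^{-t(\varrho-p)^2}}{\sqrt{4\pi t}}\sum_\ell h_p(\ell)e^{-\ell^2/4t}.\tag{2}$$
Here $I_p$ depends only on $n$ and $p$, and $H_{-1}=0$. For a pair $M_1,M_2$, the symbol $\delta$ denotes the value for $M_1$ minus the value for $M_2$.

The centralizer of $\gamma$ in $\operatorname{Isom}^+\mathbb H^n$ is $\mathbb R\times(\text{compact})$. Give it the product of length and probability measure. Then $\ell_0(\gamma)$ is the covolume of the centralizer of $\gamma$ in $\Gamma$, and we use this as the definition when $\Gamma$ has torsion.

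Orbit counting gives the following *index rule*. If $\Gamma'\lhd\Gamma$ has finite index and $\gamma\in\Gamma'$, then the sum of $\ell_0^{\Gamma'}$ over the $\Gamma'$-classes in $[\gamma]_\Gamma$ is $[\Gamma:\Gamma']\,\ell_0^\Gamma(\gamma)$.

We twice use the telescoping identity
$$1+\sum_{i=1}^m\chi^i\,(q^i-\chi q^{i-1})=(\chi q)^m\qquad(\chi=\pm1).\tag{3}$$

## 3. Proof of Theorem B

We use standard facts on quaternion algebras from [Vo]. Let $F=\mathbb Q(\sqrt{-5})$. It has class number 2 and Hilbert class field $L=\mathbb Q(i,\sqrt5)$. Let $\chi$ be the nontrivial character of its class group. The field $L$ has class number 1 and unit group $\langle i,\varphi\rangle$, with $\operatorname{Nm}_{L/F}i=1$ and $\operatorname{Nm}_{L/F}\varphi=-1$.

### The manifolds

The primes 7 and 47 split in $F$. Choose $\mathfrak p\mid7$ and $\mathfrak q\mid47$. Both are inert in $L$. Let $Q$ be the quaternion algebra over $F$ ramified exactly at $\mathfrak p$ and $\mathfrak q$. Embed $L$ in $Q$, and let $\mathcal O\supset\mathcal O_L$ be a maximal order.

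For $v\in\{\mathfrak p,\mathfrak q\}$ of residue characteristic $p$, reduction maps the norm-one group $Q_v^1$ onto $\mu_{p+1}\subset\mathbb F_{p^2}^\times$. Put $\theta_v(x)=\bar x^{(p+1)/4}$. This character has order 4 and is trivial on $-1$. It is invariant under conjugation by $\mathcal O_v^\times$, and conjugation by a uniformizer of $Q_v$ inverts it.

Since $\theta_v(\varphi^2)^2=\bar\varphi^{\,p+1}=-1$, we may identify the values of $\theta_v$ with $\mu_4(\mathbb C)$ so that $\theta_v(\varphi^2)=i$. Define
$$\Gamma_1=\{x\in\mathcal O^1:\theta_{\mathfrak p}(x)=\theta_{\mathfrak q}(x)\}/\pm1,\qquad \Gamma_2=\{x\in\mathcal O^1:\theta_{\mathfrak p}(x)=\theta_{\mathfrak q}(x)^{-1}\}/\pm1 .$$
These are cocompact lattices in $PSL_2(\mathbb C)$. Both are normal in $\mathcal O^\times/\pm1$, of index 8 by strong approximation.

A torsion element $x\ne\pm1$ of $\mathcal O^1$ has trace $0$ or $\pm1$. Trace $\pm1$ is impossible, because $Q^1_{\mathfrak p}$ is an extension of $\mu_8$ by a pro-7 group. If the trace is $0$, then $\theta_{\mathfrak p}(x)=\bar x^2=-1$ and $\theta_{\mathfrak q}(x)=\bar x^{12}=1$. So each $\Gamma_j$ is torsion-free. Put $M_j=\Gamma_j\backslash\mathbb H^3$.

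### Counting geodesics

On $\mathcal O^1$ we have $1_{\Gamma_1}-1_{\Gamma_2}=s$, where $s=\operatorname{Im}\theta_{\mathfrak p}\cdot\operatorname{Im}\theta_{\mathfrak q}$. Fix a loxodromic $\gamma\in\mathcal O^1$. Let $W[\gamma]$ be the sum of $\ell_0$ over the classes of trace $\pm\operatorname{tr}\gamma$. With hats denoting finite adelic points, consider the finite set
$$\mathcal X=F(\gamma)^\times\backslash\{h\in\hat Q^\times:h^{-1}\gamma h\in\hat{\mathcal O}\}/\hat{\mathcal O}^\times .$$
Let $R_h=F(\gamma)\cap h\hat{\mathcal O}h^{-1}$, and let $\operatorname{wt}(h)$ be the covolume of $R_h^\times/\pm1$ in the centralizer of $\gamma$.

By Skolem–Noether and strong approximation, the $\mathcal O^\times$-classes in $\mathcal O^1$ of trace $\operatorname{tr}\gamma$ correspond to the $h\in\mathcal X$ with $\chi(\operatorname{nrd}h)=1$. The index rule gives
$$\delta W[\gamma]=4\sum_{h\in\mathcal X}\bigl(1+\chi(\operatorname{nrd}h)\bigr)\,s(h^{-1}\gamma h)\operatorname{wt}(h).$$
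Right multiplication by a uniformizer of $Q_{\mathfrak p}$ preserves $\operatorname{wt}$ and reverses the sign of $s$. So the term $1$ contributes nothing.

Left multiplication by a finite idele $e$ of $F(\gamma)$ multiplies the remaining sum by $\chi(\operatorname{Nm}e)$. So $\delta W[\gamma]=0$ unless $F(\gamma)\cong L$. In that case we may take
$$\gamma=i^a\varphi^{2k},\qquad a\in\{0,1\},\quad k\ge1.$$
This element has length $k\ell_*$ and rotation angle $a\pi$. Also $s(\gamma)=(-1)^a$ for odd $k$, and $s(\gamma)=0$ for even $k$.

The group $\mathcal O_L^\times/\pm1$ has covolume $\log\varphi$, since $\varphi$ translates by $2\log\varphi$ and $i$ has order 2 in it. As $L$ has class number 1, the $\hat L^\times$-orbit of $h$ has total weight $[\hat{\mathcal O}_L^\times:\hat R_h^\times]\log\varphi$. The sum therefore factors over the primes of $F$.

* At $v=\mathfrak p,\mathfrak q$ there are two double cosets, represented by $1$ and a uniformizer. The factor is $2\operatorname{Im}\theta_v(\gamma)$. If it is nonzero, then $\gamma-\gamma^{-1}$ is a unit at $v$.
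* At any other $v$, of norm $q$, the double cosets correspond to $\gamma$-stable lattices in $L_v$ modulo $L_v^\times$. These are represented by the orders of conductor $v^j$, for $0\le j\le m=v(\gamma-\gamma^{-1})$. The sign is $\chi(v)^j$, and for $j\ge1$ the unit index is $q^j-\chi(v)q^{j-1}$. By (3) the factor is $(\chi(v)q)^m$.

The element $i(\gamma-\gamma^{-1})$ lies in $F$. It generates a principal ideal of norm $|\gamma-\gamma^{-1}|^2=D(\gamma)$. Hence
$$\delta W[\gamma]=4\ell_*\,s(\gamma)D(\gamma),\qquad D(\gamma)=\varphi^{4k}+\varphi^{-4k}-2(-1)^a .$$

Summing over $a=0,1$ gives, for odd $k$,
$$\delta h_0(k\ell_*)=0,\qquad\delta W(k\ell_*)=-16\ell_*,\qquad\delta h_1(k\ell_*)=16\ell_* .$$
All three differences vanish at every other length. The volumes are equal, so (2) shows that $M_1$ and $M_2$ are isospectral. Inverting (1) gives the stated values of $\delta\pi$. Finally, (2) gives
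$$\delta b_1=\lim_{t\to\infty}\frac{16\ell_*}{\sqrt{4\pi t}}\sum_{k>0\text{ odd}}e^{-k^2\ell_*^2/4t}=4 .\qquad\square$$

As a check, the Ruelle zeta function has order $4-2b_1$ at $0$ by [Fr], and indeed $-16+8=-2\cdot4$.

## 4. Reduction of Theorem A

From now on $F=\mathbb Q(\sqrt3)\subset\mathbb R$. We write $x\mapsto x'$ for its nontrivial automorphism, and $\infty,\infty'$ for its real places. Write $n-1=2r+\epsilon$, so $\epsilon\in\{0,1\}$. Write $r=\sum_{d\in I}d$, where $I$ is a set of distinct powers of 2.

Let $E=\prod_{d\in I}E_d$, where $E_d$ is the field $F[X]/(X^{2d}+1)$. Let $z\in E$ be the class of $X$, and give $E$ the involution $z\mapsto z^{-1}$. Each $E_d$ contains $\sqrt{-1}$ and $\sqrt3$. So the norm-one group $E^1$ contains $\Omega=\mu_3^I$.

For $\omega\in\Omega$, the characteristic polynomial of $z\omega$ on $E$ is
$$R_\omega=\prod_{d\in I}R_{\omega,d},\qquad R_{\omega,d}=X^{2d}-\tau(\omega_d)X^d+1 .$$
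Here $\tau(1)=0$, and $\tau$ takes the values $\pm\sqrt3$ at the two primitive cube roots of unity. Each $R_{\omega,d}$ is irreducible over $F$. It has exactly one root in $\zeta\mu_3$ for each primitive $4d$-th root of unity $\zeta$.

Put $\nu(\omega)=\#\{d:\omega_d=1\}$ and
$$\rho_\omega(X)=X^{-r}R_\omega(X)=\prod_{d\in I}\bigl(X^d+X^{-d}-\tau(\omega_d)\bigr).$$
For a lattice in $SO_0(n,1)$ and a polynomial $P$, let $W(P)$ be the sum of $\ell_0$ over the nontrivial classes with characteristic polynomial $P$.

**Proposition 1.** *There are hyperbolic $n$-manifolds $M_1,M_2$ of equal volume and a real function $C\not\equiv0$ with the following properties.*

*(a) We have $\delta W(P)=0$ unless*
$$P=(X-\lambda)(X-\lambda^{-1})R_\omega(X)(X-1)^\epsilon$$
*with $\lambda>1$, $\lambda+\lambda^{-1}\in\mathcal O_F$ and $\omega\in\Omega$. In that case*
$$\delta W(P)=C(\lambda)\,(-2)^{\nu(\omega)}\rho_\omega(\lambda)\,\rho_\omega(\lambda)' .$$

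*(b) If $n$ is odd, then $C$ is supported on the powers of a single number $\lambda_0$. It takes only one nonzero value, and takes it at $\lambda_0^k$ for all $k$ in an infinite arithmetic progression.*

**Proof of Theorem A.** The cancellation comes from the identity
$$(Y-\sqrt3)(Z+\sqrt3)+(Y+\sqrt3)(Z-\sqrt3)-2YZ=-6 .$$
Applying it once for each $d\in I$ gives
$$\sum_\omega(-2)^{\nu(\omega)}\rho_\omega(X)\rho_\omega(\lambda)'=(-6)^{|I|}.$$
Taking $X=\lambda$ yields $\delta W(\log\lambda)=(-6)^{|I|}C(\lambda)$. So the length spectra differ.

A class with polynomial $P$ as in (a) satisfies
$$\det(1-Xm_\gamma)=R_\omega(X)(1-X)^\epsilon,\qquad D(\gamma)=\rho_\omega(\lambda)(\lambda^{1/2}-\lambda^{-1/2})^\epsilon .$$
Therefore
$$\sum_p(-X)^p\,\delta h_p(\log\lambda)=(-6)^{|I|}C(\lambda)\,X^r\Bigl(\frac{1-X}{\lambda^{1/2}-\lambda^{-1/2}}\Bigr)^{\epsilon}.$$
Thus $\delta h_p=0$ for $p<r$, while $\delta h_r\neq0$. By (2), the manifolds are isospectral on $p$-forms for $p<r$. The heat traces on $r$-forms differ by $\delta H_r(t)$. This is not identically zero, since its first nonzero term dominates as $t\to0$.

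Now let $n$ be odd. By (b), $\delta W$ is bounded and supported on the multiples of $\log\lambda_0$. By Möbius inversion of (1), $\delta\pi$ is supported there too, and $k\,|\delta\pi(k\log\lambda_0)|$ is at most a constant times the number of divisors of $k$. Since $\delta\pi$ takes integer values, it has finite support.

Finally, $\varrho=r$, so
$$\delta b_r=\lim_{t\to\infty}(4\pi t)^{-1/2}\sum_\ell\delta h_r(\ell)e^{-\ell^2/4t}.$$
By (b), the nonzero values $\delta h_r(\ell)$ are all equal, and they occur along a full arithmetic progression. So the limit is nonzero. $\square$

## 5. The construction

We prescribe local data at a finite set $S$ of primes of $F$, and then globalize. For each $v\in S$ we choose a quadratic étale $F_v$-algebra $U_v$ and a scalar $\beta_v\in F_v^\times$. We put
$$V_v=(U_v,\beta_v\operatorname{Nm})\perp(E\otimes F_v,q_E)\perp\langle1\rangle^\epsilon,\qquad q_E(e)=\sum_d\tfrac1{2d}\operatorname{Tr}_{E_d/F}(e_d\bar e_d).$$
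The group $G_v=SO(V_v)$ contains the maximal torus $T_v=U_v^1\times(E\otimes F_v)^1$. Let $T_v^c$ be the maximal compact subgroup of $T_v$.

Call an element *regular* if its characteristic polynomial is separable. For regular $t\in T_v$ put
$$\mathcal D_v(t)=|\det(1-\operatorname{Ad}t\mid\mathfrak g/\mathfrak t)|_v .$$

### 5.1 The places

**The dyadic place.** Let $\mathfrak l=(1+\sqrt3)$ be the prime above 2, so that $|2|_{\mathfrak l}=1/4$. Take $U_{\mathfrak l}=F_{\mathfrak l}\times F_{\mathfrak l}$ and $\beta_{\mathfrak l}=1$. Thus $U^1_{\mathfrak l}=F_{\mathfrak l}^\times$.

For odd $a$, the elements $(5^a,z^a\omega^{\pm1})$ and $(5,z\omega)$ generate the same closed subgroup of $T_{\mathfrak l}$. They therefore have the same value of $\mathcal D_{\mathfrak l}$. Call this positive rational number $\mathcal D(\omega)$.

Choose positive integers $n_\omega$ proportional to $8^{\nu(\omega)}\mathcal D(\omega)$, and note that $n_\omega=n_{\omega^{-1}}$. Let $(\omega^{(j)})_{j\in J}$ be a list containing each $\omega\in\Omega$ exactly $n_\omega$ times.

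**The odd places.** Fix $d_0\in I$. The other places $v\in S$ lie above distinct rational primes $p_v\equiv-1\pmod{36\max I}$. These primes split in $F$. The places are:

* two places $u_d,v_d$ for each $d\in I$, where we abbreviate $u=u_{d_0}$ and $o=v_{d_0}$;
* $2^{|J|}+1$ *weight places* $v$, each labelled by a subset $J_v\subseteq J$. Every subset is used once, and $\{j:\nu(\omega^{(j)})\text{ is even}\}$ is used a second time.

The *type* of $v_d$ is $d$. Every other odd place has type $d_0$. The odd places other than $o$ are called *twisted*, and their number is even.

At odd $v$, let $U_v$ be the unramified quadratic extension of $F_v$. Take $\beta_v=p_v$ if $v$ is twisted, and $\beta_o=1$. Then $E\otimes F_v$ is an orthogonal sum of $r$ planes $(U_v,\operatorname{Nm})$. So $T_v=(U_v^1)^{r+1}$, with coordinates $(t_0,t_1,\dots,t_r)$, where $t_0$ belongs to the first summand of $V_v$.

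Order the coordinates so that $t_1$ belongs to $E_d$, where $d$ is the type of $v$. Let $\zeta_v$ be the $t_1$-coordinate of $z$, a primitive $4d$-th root of unity. Let $w_v$ be the automorphism of $\prod_{S}T_v$ that exchanges $t_0$ and $t_1$ at $v$. Note that $w_o$ is conjugation by an involution in $G_o$, namely the exchange of two isometric planes.

The pair $(u,o)$ will produce the two lattices. The other pairs $(u_d,v_d)$ will cancel unwanted conjugacy classes, and the weight places will produce the coefficients $(-2)^{\nu(\omega)}$.

### 5.2 Two abelian groups

Put $\xi_v=\zeta_v$ for twisted $v$, and put $\xi_o=-\zeta_o$ and $\xi_{\mathfrak l}=5$. Define
$$g_1=g=(\xi_v,z)_{v\in S},\qquad g_2=w_og .$$
Then $g_1^2=g_2^2$, and $w_vg=g$ for twisted $v$.

At each odd $v$ choose a primitive ninth root of unity $\eta_v\in U_v^1$. Identify $\mu_9/\mu_3$ with $\mathbb F_3$ by $\eta_v\mapsto1$. For $b_v\in\mu_9^2\times\mu_3^{r-1}\subset T_v$, let $(x_v,y_v)\in\mathbb F_3^2$ be the classes of its first two coordinates.

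Let $B$ be the group of all $b=(b_v)_{v\in S}$, with $b_v$ of this form at odd $v$, for which there is a vector $f\in\mathbb F_3^J$ satisfying the following conditions. Here $\sigma=\sum_jf_j$.

* At each weight place, $x_v=\sum_{j\in J_v}f_j$ and $y_v=\sigma-x_v$.
* For each $d\in I$, we have $(x_{u_d},y_{u_d})=(x_{v_d},y_{v_d})$ and $x_{u_d}+y_{u_d}=\sigma$.
* At $\mathfrak l$, we have $b_{\mathfrak l}=\bigl(1,\prod_j(\omega^{(j)})^{f_j}\bigr)$.

The element $b$ determines $f$ and $\sigma$. The finite 3-group $B$ is stable under each $w_{u_d}w_{v_d}$.

### 5.3 Small neighbourhoods

For odd $v$, let $\mathcal C_v$ be the finite set of regular torsion elements of $T_v$. Let $\mathcal C_{\mathfrak l}$ be the closure of $\{(5^a,z^a\omega):a\text{ odd},\ \omega\in\Omega\}$. This is a compact set of regular elements. Put $p_{\mathfrak l}=2$.

**Lemma 2.** *For every large $s$ there are torsion-free compact open subgroups $N_v\subset G_v$, for $v\in S$, with the following properties.*

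1. *$N_v$ is normalized by $T_v^c$, and $N_o$ is stable under the involution inducing $w_o$.*
2. *$N_v^T=N_v\cap T_v$ consists of the elements whose eigenvalues are all $\equiv1\bmod p_v^s$.*
3. *For $t\in T_v^c$, the characteristic polynomial is constant modulo $p_v$ on $tN_v$.*
4. *For $t\in\mathcal C_v$, the elements of $tN_v^T$ are regular and have distinct characteristic polynomials. Every element of $tN_v$ is $G_v$-conjugate to one of them.*
5. *For $t\in\mathcal C_v$ and $\gamma\in tN_v^T$, the set $\{h\in T_v\backslash G_v:h^{-1}\gamma h\in tN_v\}$ has volume $k_v/\mathcal D_v(t)$, where $k_v>0$ is independent of $t$ and $\gamma$.*

*Proof.* Write $\mathfrak g=\mathfrak t\oplus\mathfrak m$ as a $T_v$-module. Let $\mathcal L_{\mathfrak t}\subset\mathfrak t$ consist of the elements with integral eigenvalues. Choose a lattice $\mathcal L_{\mathfrak m}\subset\mathfrak m$ stable under the compact group in (1). For large $s$, the set $N_v=\exp p_v^s(\mathcal L_{\mathfrak t}\oplus\mathcal L_{\mathfrak m})$ is a torsion-free group satisfying (1)–(3). The first assertion of (4) holds because the eigenvalues of $t\in\mathcal C_v$ are uniformly separated.

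The map $(Y,Z)\mapsto\log(t^{-1}e^{-Y}te^{Z}e^{Y})$ on $\mathfrak m\times\mathfrak t$ has derivative $(1-\operatorname{Ad}t^{-1})Y+Z$ at the origin. The inverse of this derivative is bounded uniformly on $\mathcal C_v$. By the $p$-adic inverse function theorem, for large $s$ the map $(Y,Z)\mapsto e^{-Y}te^Ze^Y$ is a bijection
$$\mathcal Y_t\times p_v^s\mathcal L_{\mathfrak t}\longrightarrow tN_v,\qquad\mathcal Y_t=p_v^s(1-\operatorname{Ad}t^{-1})^{-1}\mathcal L_{\mathfrak m}.$$
This completes (4). It also identifies the set in (5) with the image of $\exp\mathcal Y_t$, whose volume is proportional to $\mathcal D_v(t)^{-1}$. $\square$

Fix such an $s$ with $2^{s-2}\ge8\max I$, and put $N=\prod_{v\in S}N_v$. For each $j$, the cosets $g_j^abN$ with $a\in\mathbb Z/2^{s-2}$ and $b\in B$ are distinct.

### 5.4 The lattices

Put $\eta_{\mathfrak l}=1$. By strong approximation, there is an element of $\mathcal O_F$ that exceeds 2 at $\infty$, lies in $(-2,2)$ at $\infty'$, and is as close as we wish to $\xi_v\eta_v+(\xi_v\eta_v)^{-1}$ at each $v\in S$. Write it as $\lambda_*+\lambda_*^{-1}$, with $\lambda_*>1$, and let $L_*=F(\lambda_*)$. We obtain identifications
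$$L_*\otimes F_v=U_v,\qquad\lambda_*\equiv\xi_v\eta_v\pmod{p_v^s}\qquad(v\in S).\tag{4}$$

The number of twisted places is even. So some $\beta\in F^\times$ fails to be a local norm from $L_*$ exactly at those places. Put
$$V=(L_*,\beta\operatorname{Nm})\perp(E,q_E)\perp\langle1\rangle^\epsilon,\qquad G=SO(V).$$
This space has signature $(n,1)$ at $\infty$ and is definite at $\infty'$. At $v\in S$ we identify it with $V_v$ by a map that is $U_v$-linear on the first summand.

For finite $v\notin S$, write $\beta=\operatorname{Nm}c_v$, with $c_v$ a unit for almost all $v$. Put
$$\Lambda_v=c_v^{-1}\mathcal O_{L_*,v}\perp\mathcal O_v[z]\perp\mathcal O_v^\epsilon,\qquad K_v=SO(\Lambda_v).$$
The lattice $\Lambda_v$ is integral, and its discriminant module $\Lambda_v^\vee/\Lambda_v$ has length at most one.

Let $G(F)^+=G(F)\cap SO_0(n,1)$, and put $g_0=g^2$. For $j=0,1,2$ define
$$K^{(j)}=\langle g_j\rangle BN\times\prod_{v\notin S}K_v,\qquad\Gamma_j=G(F)^+\cap K^{(j)} .$$
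These are cocompact lattices, because $V$ is anisotropic over $F$.

They are torsion-free. Indeed, suppose that $\gamma\in\Gamma_j$, with $j\in\{1,2\}$, has prime order, and that its $S$-component lies in $g_j^abN$. Since $N$ is torsion-free, the order is 2 or 3. If it is 2, then $b=1$ and $4\max I$ divides $a$, so $\gamma\in N_u$. If it is 3, then $a=0$ and $b^3=1$, so $f=0$ and $\gamma\in N_{\mathfrak l}$. Both cases are impossible. Put $M_j=\Gamma_j\backslash\mathbb H^n$.

Let $\operatorname{sp}$ denote the spinor norm, and $F_+^\times$ the totally positive elements. Strong approximation for the spin group and the description of global spinor norms [OM, 104:4 and 101:8] give
$$G(F)^+K=\operatorname{sp}^{-1}(F_+^\times\operatorname{sp}K)\tag{5}$$
for every compact open subgroup $K\subset G(\mathbb A_f)$. This is a normal subgroup of finite index with abelian quotient.

The elements $g_1$ and $g_2$ are conjugate. It follows that $H=G(F)^+K^{(j)}$ is the same group for $j=1,2$, and that $[\Gamma_1:\Gamma_0]=[\Gamma_2:\Gamma_0]$. In particular $M_1$ and $M_2$ have equal volume.

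## 6. Counting conjugacy classes

### 6.1 Stable conjugacy

We recall the standard parametrization; compare [Mi]. Let $k$ be $F$ or a completion of $F$, and let $\gamma\in G(k)$ be regular. The image of $\gamma-1$ is free of rank one over the étale algebra $\mathcal E$ that $\gamma$ generates on it. This algebra has the involution $\gamma\mapsto\gamma^{-1}$, with fixed algebra $\mathcal E^+$. The centralizer of $\gamma$ is $T=\mathcal E^1$.

For $\alpha\in(\mathcal E^+)^\times$, let $V_\alpha$ be $V$ with its bilinear form replaced by $\langle\alpha x,y\rangle$ on that image. If $V_\alpha\cong V$, choose an isometry $\phi:V_\alpha\to V$ of determinant $\operatorname{Nm}_{\mathcal E^+/k}\alpha$. We call $\iota(x)=\phi x\phi^{-1}$ an *admissible embedding* of $T$ with invariant $\alpha$, and put $\gamma_\alpha=\iota(\gamma)$.

The *stable class* of $\gamma$ consists of the elements of $G(k)$ that are $G(\bar k)$-conjugate to it. Its $G(k)$-classes are represented by the $\gamma_\alpha$, as $\alpha$ runs over the classes in $(\mathcal E^+)^\times/\operatorname{Nm}\mathcal E^\times$ with $V_\alpha\cong V$.

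Now let $\gamma\in G(F)^+$ be regular and loxodromic. Each irreducible factor $R\ne X-1$ of its characteristic polynomial is self-reciprocal, since $V$ is definite at $\infty'$. It therefore defines a quadratic field extension $\mathcal E_R/\mathcal E_R^+$. For a local class $\alpha$ at $v$, let $\kappa_{R,v}(\alpha)=\pm1$ be the product of its norm residue symbols for this extension at the places above $v$. We use three facts.

* At a finite place, $V_\alpha\cong V$ if and only if $\prod_R\kappa_{R,v}(\alpha)=1$. Indeed, scaling by a non-norm on one local field factor preserves the determinant and changes the Hasse invariant [Mi, §2].
* At $\infty$ and $\infty'$, the signature forces $\alpha$ to be trivial.
* A family $(\alpha_v)$, trivial almost everywhere, comes from a global class if and only if $\prod_v\kappa_{R,v}(\alpha_v)=1$ for every $R$. The global class is then unique. This is class field theory.

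### 6.2 The counting formula

From now on, $a$ runs over the classes modulo $2^{s-2}$ with $a\equiv1\bmod4$.

Call a loxodromic $\gamma\in G(F)^+$ *relevant* if its characteristic polynomial is integral and it is stably conjugate at $\mathfrak l$ to an element of some $(5^a,z^a\omega)N_{\mathfrak l}^T$. Such an element is regular.

By Kronecker's theorem, all irreducible factors of its characteristic polynomial have only roots of unity as roots, except for the factor that vanishes at $e^{\ell(\gamma)}$. Distinct roots of unity are incongruent modulo 4, and none is congruent to $5^{\pm a}$ modulo 8. Also, $z^a\omega$ has characteristic polynomial $R_\omega$. So these factors, apart from $X-1$, are the $R_{\omega,d}$ for $d$ in some subset $I(\gamma)\subseteq I$.

For $A\subseteq I(\gamma)$, let $\kappa_{A,v}$ be the product of the corresponding characters. For a compact open set $Z\subset G(F_v)$ define
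$$O_v^A(\gamma,Z)=\sum_\alpha\kappa_{A,v}(\alpha)\operatorname{vol}\{h\in T(F_v)\backslash G(F_v):h^{-1}\gamma_\alpha h\in Z\}.$$
Here $T$ is identified with the centralizer of $\gamma_\alpha$. For almost all $v$, the Haar measures give volume one to $K_v$ and to the maximal compact subgroup of $T(F_v)$.

For $v\in S$, abbreviate $O_v^A(\gamma,t)=O^A_v(\gamma,t_vN_v)$, where $t_v$ is the $v$-component of $t$. Put
$$\Sigma^A(\gamma)=\sum_a\sum_{b\in B}\Bigl(\prod_{v\in S}O_v^A(\gamma,g_1^ab)-\prod_{v\in S}O_v^A(\gamma,g_2^ab)\Bigr).$$

**Lemma 3.** *We have*
$$\delta W(P)=\sum_\gamma c(T)\sum_{A\subseteq I(\gamma)}\Sigma^A(\gamma)\prod_{v\notin S}O_v^A(\gamma,K_v).$$
*Here $\gamma$ runs over the relevant stable classes with characteristic polynomial $P$, the product is over finite places, and $c(T)>0$ depends only on the torus $T$.*

*Proof.* By the index rule, the classes contained in $\Gamma_0$ contribute equally to $M_1$ and $M_2$. The set $K^{(j)}\setminus K^{(0)}$ is the disjoint union of
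$$\mathcal K_j=\bigcup_ag_j^aBN\times\prod_{v\notin S}K_v$$
and its inverse. Inversion preserves $P$ and $\ell_0$. So it suffices to count the classes in $\Gamma_j\cap\mathcal K_j$ and double the result. These classes are relevant, by Lemma 2.

Fix a relevant $\gamma$, and let $Z=\{h\in G(\mathbb A_f):h^{-1}\gamma h\in\mathcal K_j\}$. The element $-1\in\mathcal E^1$ lies outside $G(F)^+$, so the $G(F)$-class and the $G(F)^+$-class of $\gamma$ coincide. Put $T(F)^+=T(F)\cap G(F)^+$. The $\Gamma_j$-classes in $\Gamma_j\cap\mathcal K_j$ that are $G(F)$-conjugate to $\gamma$ correspond to $T(F)^+\backslash(Z\cap H)/K^{(j)}$. The sum of $\ell_0$ over them is
$$\operatorname{vol}\bigl(T(F)^+\backslash(T(F\otimes\mathbb R)^\circ\times(Z\cap H))\bigr)\big/\operatorname{vol}K^{(j)} .$$

We claim that every coset of $H$ gives the same volume as $H$ itself. The set $Z$ is invariant on the left under $T(F_{\mathfrak l})$, whose spinor norms are all of $F_{\mathfrak l}^\times$. It is invariant on the right under $\prod_{v\in S}T_v^c\times\prod_{v\notin S}K_v$, whose spinor norms include $\hat{\mathcal O}_F^\times$. Since $\mathfrak l$ generates the narrow class group of $F$, (5) shows that these translations permute the cosets of $H$ transitively. This proves the claim.

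The sum of $\ell_0$ is therefore $\operatorname{vol}(T(\mathbb A_f)\backslash Z)$ times a positive constant. This constant depends only on $T$, and not on $j$.

Now sum over the $G(F)$-classes in the stable class. By §6.1 and Hasse–Minkowski, they correspond to the families of local classes satisfying $\prod_v\kappa_{R,v}(\alpha_v)=1$ for all $R$. The product of these conditions holds automatically, so we may omit the factor vanishing at $e^{\ell(\gamma)}$. The remaining conditions are detected by $2^{-|I(\gamma)|}\sum_A\prod_v\kappa_{A,v}(\alpha_v)$. For almost all $v$, only the trivial class meets $K_v$, and the local factor is 1. The formula follows. $\square$

## 7. Proof of Proposition 1

### Step 1: only $A=I$ contributes

For $t\in\mathcal C_v$, Lemma 2 gives
$$O_v^A(\gamma,t)=\frac{k_v}{\mathcal D_v(t)}\,\kappa_{A,v}(\iota)\tag{6}$$
if some admissible embedding $\iota$ satisfies $\iota(\gamma)\in tN_v^T$. Such an $\iota$ is unique, and $\kappa_{A,v}(\iota)$ denotes the value of $\kappa_{A,v}$ on its invariant. If there is no such $\iota$, then $O_v^A(\gamma,t)=0$.

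Let $v$ be twisted of type $d$, and let $t=(t_0,\dots,t_r)$ be the $v$-component of $g^a$ times an element of $\mu_9^2\times\mu_3^{r-1}$. The only eigenvalues of $t$ with 2-primary part $\zeta_v^a$ are $t_0$ and $t_1$. Moreover, $t$ is regular unless $t_0=t_1$. We have three rules.

* **(i)** If $d\notin A$, then $O_v^A(\gamma,w_vt)=O_v^A(\gamma,t)$.
* **(ii)** If $d\in A$ and $t_0\ne t_1$, then $O_v^A(\gamma,w_vt)=-O_v^A(\gamma,t)$.
* **(iii)** If $d\in A$ and $O_v^A(\gamma,t)\ne0$, then $x_vy_v=0$.

Rule (i) is trivial if $t_0=t_1$, so for (i) and (ii) we may use (6). Exchanging the first two planes of $V_v$ is admissible, with invariant $(p_v^{-1},p_v,1,\dots,1)$. This is a non-norm on exactly those two planes. Among the factors indexed by $A$, only $R_{\omega,d}$ can have a root with 2-primary part $\zeta_v^a$, and it has exactly one. This proves (i) and (ii).

For (iii), that root lies in $\zeta_v^a\mu_3$. By Lemma 2(3), it equals $t_0$ or $t_1$.

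The map $w_uw_o$ carries $g_1^aB$ onto $g_2^aB$, and $O^A_o(\gamma,\cdot)$ is $w_o$-invariant. Hence
$$\Sigma^A(\gamma)=\sum_{t=g^ab}\bigl(O_u^A(\gamma,t)-O_u^A(\gamma,w_ut)\bigr)\prod_{v\in S\setminus\{u\}}O_v^A(\gamma,t).$$
By (i), this vanishes unless $d_0\in A$.

Suppose that $d_0\in A$. The terms with $x_u=y_u$ sum to zero, since they are indexed by a $w_u$-stable set. By (iii), nonzero terms have $x_uy_u=0$. For these terms, $x_u\ne y_u$ is equivalent to $\sigma\ne0$. So (ii) gives
$$\Sigma^A(\gamma)=2\sum_{t=g^ab,\ \sigma\ne0}\ \prod_{v\in S}O_v^A(\gamma,t).\tag{7}$$
If some $d\in I$ is not in $A$, then by (i)–(iii) the involution $w_{u_d}w_{v_d}$ reverses the sign of every term of (7). Thus $\Sigma^A(\gamma)=0$ unless $A=I$.

It follows that only the polynomials in Proposition 1(a) can contribute. For them $\mathcal E=L\times E$, where $L=F(\lambda)$. The stable classes in question are those of the elements $\gamma\omega=(\lambda,z\omega)$, where $\gamma=(\lambda,z)$ runs over the stable classes with $\omega=1$.

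Fix such a $\gamma$. All the elements $\gamma\omega$ have the same torus $T$, the same admissible embeddings and the same characters $\kappa_v=\kappa_{I,v}$. We drop the superscript $I$ and write $\rho_\omega=\rho_\omega(\lambda)$.

### Step 2: the places in $S$

We claim that
$$\Sigma(\gamma\omega)=(-8)^{\nu(\omega)}\,\Sigma_0(\gamma),\tag{8}$$
with $\Sigma_0(\gamma)$ independent of $\omega$.

*The dyadic place.* Suppose that $\iota(\gamma\omega)\in(5^a,z^a\tilde\omega)N_{\mathfrak l}^T$. Comparing roots of unity as in §6.2 shows that $\tilde\omega=\omega$, and that $\iota(\gamma\omega)=(\lambda^{\pm1},z^a\omega)$ with $\lambda^{\pm1}\equiv5^a\bmod2^s$. Taking pro-2 parts gives $\iota(\gamma)=(\lambda^{\pm1},z^a)$.

Conversely, an embedding with $\iota(\gamma)=(\lambda^{\pm1},z^a)$ fixes $\Omega$, because $z\mapsto z^a$ fixes $\sqrt{-1}$ in each $E_d$. So $\gamma\omega$ is relevant exactly when $\gamma$ is. The factor at $\mathfrak l$ in (7) is zero unless $b_{\mathfrak l}=(1,\omega)$. In that case it equals $\Phi_{\mathfrak l}(a)/\mathcal D(\omega)$, with $\Phi_{\mathfrak l}(a)$ independent of $\omega$.

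Since $5^a\equiv5$ and $5^{-a}\equiv13\bmod16$, the number $\lambda$ determines both $a$ and $\iota(\gamma)$. So for each $\lambda$, at most one $a$ contributes and at most one stable class $\gamma$ is relevant.

*The odd places.* For $x+y\ne0$ in $\mathbb F_3$, let $\Phi_v(a;x,y)$ be the sum of $O_v(\gamma\omega,g^ab_v)$ over the $b_v\in\mu_9^2\times\mu_3^{r-1}$ with classes $(x,y)$.

If some term is nonzero, then by Lemma 2(3) the reduction of $\lambda$ has order divisible by 9. The characteristic polynomials of all the $\gamma\omega$ are then separable modulo $v$. So only regular elements $g^ab_v$ contribute, and (6) applies with $\mathcal D_v=1$.

Thus $\Phi_v$ is $k_v$ times the sum of $\kappa_v(\iota)$ over those $\iota$ with $\iota(\gamma\omega)\in\bigcup_{b_v}g^ab_vN_v^T$. This union is stable under the 3-torsion of $T_v$, which contains $\iota(\omega)$. Hence $\Phi_v$ is independent of $\omega$.

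At twisted places, (ii) and (iii) give
$$\Phi_v(a;0,\sigma)=-\Phi_v(a;\sigma,0),\qquad\Phi_v(a;x,y)=0\ \text{ if }xy\ne0.\tag{9}$$

*The weight places.* By (9), a nonzero term in (7) requires every subset sum of $f$ to be $0$ or $\sigma$. Subsets of size one and two show that $f$ has a single nonzero entry, $f_j=\sigma$. The condition at $\mathfrak l$ reads $(\omega^{(j)})^\sigma=\omega$, which leaves $n_\omega$ choices of $j$.

For each such $j$, the number of weight places with $j\notin J_v$ is $2^{|J|-1}$ if $\nu(\omega)$ is even, and $2^{|J|-1}+1$ otherwise. As $|J|\ge3$, (7) becomes
$$\Sigma(\gamma\omega)=\frac{2(-1)^{\nu(\omega)}n_\omega}{\mathcal D(\omega)}\sum_{a,\ \sigma=\pm1}\Phi_{\mathfrak l}(a)\prod_{v\text{ weight}}\Phi_v(a;\sigma,0)\prod_{d\in I}\ \sum_{x+y=\sigma}\Phi_{u_d}(a;x,y)\Phi_{v_d}(a;x,y).\tag{10}$$
The choice of $n_\omega$ now gives (8).

### Step 3: the places outside $S$

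Let $\chi=\prod_v\chi_v$ be the quadratic character of $L/F$.

**Lemma 4.** *For finite $v\notin S$,*
$$O_v(\gamma\omega,K_v)=e_v(\gamma)\,\chi_v(\rho_\omega)\,|\rho_\omega|_v^{-1},$$
*with $e_v(\gamma)$ independent of $\omega$. The element $\gamma_*=(\lambda_*,z)\in L_*^1\times E^1$ satisfies $e_v(\gamma_*)\ne0$. If $n$ is odd, then $e_v(\gamma^k)=e_v(\gamma)$ for odd $k$.*

*Proof.* The group $G(F_v)$ acts transitively on the lattices isometric to $\Lambda_v$, because $\Lambda_v$ admits a reflection. So, up to the factor $\operatorname{vol}K_v$,
$$O_v(\gamma\omega,K_v)=\sum_\alpha\kappa_v(\alpha)\sum_\Lambda\operatorname{vol}(\operatorname{Stab}_{T(F_v)}\Lambda)^{-1}.$$
Here $\Lambda$ runs over the $T(F_v)$-orbits of $\gamma\omega$-stable lattices in $V_\alpha$ that are isometric to $\Lambda_v$.

The roots of $R_\omega$ have distinct 2-primary parts, none equal to $\pm1$. Since $v$ is odd, $R_\omega$ is separable modulo $v$ and has no root $\pm1$ there. So $\mathcal O_v[z\omega]$ is the maximal order of the unramified algebra $E\otimes F_v$.

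The element $\gamma\omega$ acts by $\pm1$ on $\Lambda^\vee/\Lambda$, as this module has length at most one. Therefore any stable orthogonal summand of $\Lambda$ on which $\gamma\omega$ has no residual eigenvalue $\pm1$ is unimodular.

Call $\Lambda$ *split* if its intersection with the $E$-part of $V_\alpha$ is an orthogonal summand. The set of split lattices does not depend on $\omega$, so neither does their total contribution $s_v$. Their $E$-part is unimodular, which determines the $E$-component of $\alpha$, and hence $\kappa_v(\alpha)$. So $s_v\ne0$ as soon as one split lattice exists. For $\gamma_*$, the lattice $\Lambda_v$ is one.

Put $m=v(\rho_\omega)$. If $m=0$, then $R_\omega$ is coprime modulo $v$ to the rest of the characteristic polynomial, and every $\Lambda$ is split.

Suppose that $m>0$. Then $\lambda\not\equiv\pm1$, so $L_v$ is split or unramified, with maximal order $\mathfrak o=\mathcal O_v[\lambda]$. Let $\varpi$ be a uniformizer of $F_v$, and let $q$ be the norm of $v$. By Hensel's lemma, $R_\omega$ has a root $\zeta\in\mathfrak o^1$ with $\lambda-\zeta\in\varpi^m\mathfrak o^\times$.

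Every $\Lambda$ is then an orthogonal sum $\Lambda_1\perp\Lambda_2$, where $\Lambda_1$ is a unimodular lattice in the sum of the $\lambda$-plane and the $\zeta$-plane. On these two planes, $\gamma\omega$ generates the ring
$$\{(x,y)\in\mathfrak o^2:x\equiv y\bmod\varpi^m\}.$$
Indeed, it generates a subring, and by the resultant both rings have colength $2m$ in $\mathfrak o^2$.

Thus $\Lambda_1$ is obtained by gluing two hermitian $\mathfrak o$-lattices of rank one along an anti-isometry of their discriminant modules $\mathfrak o/\varpi^i$, where $0\le i\le m$. For each $i$ there is exactly one choice of $\alpha$ on the two planes, and exactly one orbit of such lattices. Compared with $i=0$:

* the sign $\kappa_v(\alpha)$ is multiplied by $\chi_v(\varpi)^i$, since the form on the $\zeta$-plane is scaled by $\varpi^i$;
* for $i\ge1$, the stabilizer has index $q^i-\chi_v(\varpi)q^{i-1}$, the order of the norm-one group of $\mathfrak o/\varpi^i$, which permutes the anti-isometries simply transitively;
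* the isometry class of $\Lambda_1$ is unchanged, since it is unimodular of fixed rank and determinant.

By (3), the total is $s_v\,(\chi_v(\varpi)q)^m$. This proves the formula, with $e_v=s_v$, whenever $v$ is unramified in $L$.

If $v$ ramifies in $L$, then $\lambda^d+\lambda^{-d}\equiv\pm2$ for all $d$, so $m=0$. Modulo $v$, the ratio $\rho_\omega/\rho_1$ is a product of factors
$$1\pm\tfrac{\sqrt3}2=\Bigl(\tfrac{1\pm\sqrt3}2\Bigr)^2 .$$
Hence $\chi_v(\rho_\omega)=\chi_v(\rho_1)$, and the formula holds with $e_v=\chi_v(\rho_1)s_v$.

Finally, let $n$ be odd. The $L$-part of a split lattice is then binary, with discriminant of valuation at most one. So it is a module over the maximal order of $L_v$. Hence $\gamma$ and $\gamma^k$ have the same split lattices for odd $k$. At ramified $v$ they also have the same $\rho_1$ modulo $v$. $\square$

Suppose that $\Sigma_0(\gamma)\ne0$. We evaluate $\chi_v(\rho_\omega)|\rho_\omega|_v$ at the remaining places.

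* At odd $v\in S$, Step 2 shows that $L$ is unramified and $\rho_\omega$ is a unit. The value is $1$.
* At $\mathfrak l$, the field $L$ splits and $\lambda^d+\lambda^{-d}\equiv2\bmod16$. The value is $4^{-\nu(\omega)}$.
* At $\infty$, the character is trivial and $\rho_\omega>0$. The value is $\rho_\omega$.
* At $\infty'$, the character is the sign. The value is $\rho_\omega'$.

The product formulas for $|\cdot|$ and $\chi$ now give
$$\prod_{v\notin S}\chi_v(\rho_\omega)|\rho_\omega|_v^{-1}=4^{-\nu(\omega)}\rho_\omega\rho_\omega' .$$
Together with (8) and Lemmas 3 and 4, this proves Proposition 1(a), with
$$C(\lambda)=c(T)\,\Sigma_0(\gamma)\prod_{v\notin S}e_v(\gamma).$$
We put $C(\lambda)=0$ if there is no relevant $\gamma$.

### Step 4: $C(\lambda_*)\ne0$

By Lemma 4, it suffices to show that (10) is nonzero for $\gamma_*$. By (4), only $a=1$ contributes, and $\Phi_{\mathfrak l}(1)\ne0$.

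At an odd place, a contributing element $gb_v$ has the same eigenvalues as $(\xi_v\eta_v,z)$. So exactly one of its coordinates has a nontrivial 3-primary part, and that coordinate is $(\xi_v\eta_v)^{\pm1}$.

At twisted places this forces $b_v$ to be $(\eta_v,1,\dots,1)$ or $(1,\eta_v,1,\dots,1)$. In particular only $\sigma=1$ contributes. At $o$, given $\sigma=1$, only the first of these is possible, because $\xi_o\ne\zeta_o$. At every odd place $\Phi_v(1;1,0)=k_v$.

By (9), the last sum in (10) therefore equals $k_uk_o$ for $d=d_0$, and $2k_{u_d}k_{v_d}$ for $d\ne d_0$. So (10) is nonzero.

### Step 5: odd dimensions

Let $n$ be odd. The determinant of the $E$-part of $V$ does not depend on the hermitian form on it. So $\det V$ determines $L$, and $L=L_*$ for every contributing $\lambda$. By Dirichlet's theorem, the positive units of $L_*$ of relative norm one form an infinite cyclic group. Let $\lambda_0>1$ generate it.

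We claim that if $C(\lambda)\ne0$ and $k>0$ is prime to 6, then
$$C(\lambda^k)=C(\lambda).\tag{11}$$
Choose $\tilde k=\pm k$ with $\tilde k\equiv1\bmod4$. The element $\gamma^{\tilde k}$ has the same torus as $\gamma$, the same factor $R_1$, and the same numbers $e_v$.

By (6) and (7), $\Sigma(\gamma)$ is a fixed multiple of $\sum_\iota\prod_{v\in S}\kappa_v(\iota_v)$. The sum is over the tuples of admissible embeddings for which $\iota(\gamma)$ lies in the subset $\{g^ab:\sigma\ne0\}$ of the finite abelian group $\prod_{v\in S}T_v^c/N_v^T$.

The $\tilde k$-th power map is a bijection on the $\{2,3\}$-primary part of this group, and it preserves that subset. One element $\iota(\gamma)$ lies in the $\{2,3\}$-primary part. Hence all do, since by Lemma 2(2) the order depends only on the eigenvalues. So $\gamma$ and $\gamma^{\tilde k}$ give the same sum, which proves (11).

Now suppose that $C$ is nonzero at both $\lambda_0^{k_1}$ and $\lambda_0^{k_2}$. At $\mathfrak l$, both numbers are congruent to $5^{\pm1}$ modulo 16, so their logarithms have the same valuation. Thus $k_1/k_2$ is a 2-adic unit. Modulo $u$, both have order divisible by 9 and not by 27. Thus $k_1/k_2$ is a 3-adic unit.

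The two numbers therefore have a common power with exponents prime to 6. By (11), $C$ takes the same value on both. Moreover, (11) shows that it takes this value at $\lambda_*^{1+6j}$ for all $j\ge0$. This proves Proposition 1(b), and completes the proof of Theorem A. $\square$
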